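\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\textit{\roman*.)}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ad}{\operatorname{ad}_\star}
\newcommand{\Cohom}{\mathrm{H}}
\newcommand{\formal}[1]{[\![#1]\!]}

\title{Holomorphic Symplectic Manifolds without\\ Deformation Quantization}
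\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct holomorphic symplectic manifolds, in every even complex dimension at least $40$, whose structure sheaf admits no deformation quantization. Hence the existence theorem of De Wilde--Lecomte and Fedosov fails for complex manifolds. The examples are arbitrarily small deformations of a quantizable quasi-projective variety.
\end{abstract}

\tableofcontents

\section{Introduction}

Every real symplectic manifold carries a star product, by the theorems of De Wilde--Lecomte \cite{DL} and Fedosov \cite{Fed}, and Kontsevich extended this to all real Poisson manifolds \cite{Kon03}. A complex manifold $X$ may have very few global holomorphic functions, so one deforms the sheaf $\cO_X$ instead. If $X$ is holomorphic symplectic, the Weyl--Moyal product does this in each Darboux chart, and any two of these local algebras are locally isomorphic. The isomorphisms need not satisfy the cocycle condition, which leaves the following question:
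\begin{itemize}
\item Does every holomorphic symplectic manifold admit a deformation quantization, i.e.\ a sheaf of algebras glued from local star products?
\end{itemize}

Two kinds of partial answers are known. Nest and Tsygan \cite{NT} proved existence when the maps $\Cohom^i(X,\C)\to\Cohom^i(X,\cO_X)$ are onto for $i=1,2$, which covers Stein manifolds and compact K\"ahler manifolds. Under related cohomological hypotheses, symplectic varieties were treated by Bezrukavnikov and Kaledin \cite{BK}, and Poisson varieties by Yekutieli \cite{Yek} and Van den Bergh \cite{VdB}. Without such hypotheses one obtains a weaker object, an algebroid stack, see \cite{Kas,Kon01,PS,CH}.

The first obstruction to gluing a sheaf of algebras is governed by a Rozansky--Witten class \cite{NT,BGNT}. That this class is non-zero does not rule out a quantization, as K3 surfaces show. Moreover, the obstruction depends quadratically on a free choice made in first order, so a counterexample has to defeat all these choices at once. Non-quantizable Poisson algebras are known in the singular setting \cite{Mat}, but we know of no earlier example of a non-quantizable complex manifold, whether symplectic or Poisson.

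In this paper we answer the question in the negative. We construct a holomorphic family of symplectic manifolds $X_s$ in which $X_0$ is quasi-projective and quantizable, while $X_s$ has no quantization for small $s\neq0$, see Theorem~\ref{thm:Main}. The examples are non-compact and complex analytic. We do not decide the question for compact manifolds or for algebraic varieties.

Our method comes from the work of Dippell, Esposito and Schnitzer on homogeneous star products \cite{DES}. They grade the quantization problem on the dual of a Lie algebroid so that the higher obstructions lie in homogeneous components which are zero. We apply such a degree count to the terms that could cancel an obstruction. Starting from an identity of Groenewold--van Hove type \cite{Gro,vH}, we write down three commuting homogeneous Hamiltonians and suspend their flows over a complex torus. The geometry then forces the first order of an arbitrary quantization to be homogeneous, and the components from which a cancellation could come turn out to vanish.

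\paragraph{Organization of the paper}
Section~\ref{sec:Prelim} recalls holomorphic star products and attaches a first order class to every quantization. The Hamiltonians and the degree count are the subject of Section~\ref{sec:Hamiltonians}. In Section~\ref{sec:Suspension} we build the manifolds $X_s$ and study their first order classes. The obstruction is computed in Section~\ref{sec:NonExistence}, where we also deduce the main theorem.

\section{Preliminaries}
\label{sec:Prelim}

\subsection{Holomorphic Star Products}

The material of this subsection is standard, see \cite{NT,KS}. Let $X$ be a complex manifold with a holomorphic symplectic form and Poisson bracket $\{\cdot,\cdot\}$. We write $V_f=\{f,\cdot\}$, so that $[V_f,V_g]=V_{\{f,g\}}$. By the Poincar\'e lemma, $f\mapsto V_f$ identifies $\cO_X/\C$ with the sheaf of vector fields preserving the bracket.

\begin{definition}[Quantization]\
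\begin{enumerate}
\item A \emph{star product} on an open set $U\subseteq X$ is an associative $\C\formal{\hbar}$-bilinear product
\[
f\star g=fg+\sum_{r\geq1}\hbar^rC_r(f,g)
\]
on $\cO_U\formal{\hbar}$ with unit $1$, where the $C_r$ are holomorphic bidifferential operators and $C_1(f,g)-C_1(g,f)=\{f,g\}$.
\item An \emph{equivalence} of star products is an algebra isomorphism $S=\id+\sum_{r\geq1}\hbar^rS_r$ with holomorphic differential operators $S_r$.
\item A \emph{quantization} of $X$ is a sheaf $\cA$ of $\C\formal{\hbar}$-algebras together with trivializations $\cA|_{U_\alpha}\cong(\cO_{U_\alpha}\formal{\hbar},\star_\alpha)$ over an open cover, such that the $\star_\alpha$ are star products and the gluing maps are equivalences.
\end{enumerate}
\end{definition}

These sheaves are called DQ-algebras in \cite{KS}. In Darboux coordinates, consisting of positions $y$ and momenta $\hat y$ with $\{\hat y,y\}=1$, we put
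\[
P=\sum_y\bigl(\partial_{\hat y}\otimes\partial_y-\partial_y\otimes\partial_{\hat y}\bigr).
\]
We write $P^r(f,g)$ for the function obtained by applying $P^r$ to $f\otimes g$ and multiplying. The \emph{Weyl--Moyal product} is $f\star g=\sum_r\frac{\hbar^r}{2^rr!}P^r(f,g)$, and its commutator is
\begin{equation}
\label{eq:Commutator}
\ad(f)(g)=[f,g]_\star=\hbar\{f,g\}+\frac{\hbar^3}{24}P^3(f,g)+O(\hbar^5).
\end{equation}
The next theorem is the only result on star products that we quote. As for real manifolds, it is a consequence of the Hochschild--Kostant--Rosenberg Theorem and the Poincar\'e lemma.

\begin{theorem}[Local normal form \cite{NT,KS}]
\label{thm:NormalForm}
Let $\star$ be a star product on the domain of a Darboux chart. Then every point has a neighbourhood on which $\star$ is equivalent to the Weyl--Moyal product of this chart.
\end{theorem}

\begin{lemma}
\label{lem:Automorphisms}
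Let $R$ be a $\C\formal{\hbar}$-linear automorphism of the Weyl--Moyal sheaf with $R\equiv\id$ modulo $\hbar$. Then there are sections $f,k$ of $\cO/\C$ with
\[
\log R=\hbar V_f+\hbar^2V_k+O(\hbar^3).
\]
The same holds if some of the Darboux coordinates are treated as formal variables.
\end{lemma}

\begin{proof}
The leading coefficient of a derivation of $\star$ is a derivation of both the pointwise product and the bracket. It is therefore a locally Hamiltonian vector field. For the derivation $\log R$ this gives $f$. By \eqref{eq:Commutator} we have $\ad(f)=\hbar V_f+O(\hbar^3)$, so the same argument applied to $\log R-\ad(f)$ gives $k$.
\end{proof}

\subsection{The First Order Class}

We call a star product \emph{even} if $C_1=\frac12\{\cdot,\cdot\}$ and $C_2$ is symmetric. The Weyl--Moyal product of any Darboux chart is even. By Theorem~\ref{thm:NormalForm}, every quantization can thus be trivialized by even star products on a sufficiently fine cover.

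\begin{lemma}
\label{lem:FirstOrderClass}
Let $\cA$ be a quantization of $X$, trivialized by even star products.
\begin{enumerate}
\item The gluing maps have the form $\id+\hbar V_{f_{\alpha\beta}}+O(\hbar^2)$, where $(f_{\alpha\beta})$ is a \v{C}ech cocycle with values in $\cO_X/\C$.
\item Its class $\kappa(\cA)\in\Cohom^1(X,\cO_X/\C)$ does not depend on the trivializations.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be an equivalence between even star products. Their first orders agree, so $S_1$ is a vector field. Both commutators are $\hbar\{\cdot,\cdot\}+O(\hbar^3)$, so $S_1$ preserves the bracket. First orders add under composition. This gives the cocycle condition, and it shows that a change of even trivializations alters $(f_{\alpha\beta})$ by a coboundary.
\end{proof}

We call $\kappa(\cA)$ the \emph{first order class}. It is compatible with pull-back along symplectic covering maps.

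\section{Homogeneous Hamiltonians}
\label{sec:Hamiltonians}

\subsection{Construction}

Consider the set
\[
K=\{(j,k)\in\Z^2\mid 0\leq j\leq3,\ \ 3-j\leq k\leq7-2j\},
\]
which has $14$ elements. Let $M=T^*\C^{17}$, with positions $x,a,b,c_{jk}$ and momenta $\xi=\hat x,\hat a,\hat b,\hat c_{jk}$, where $(j,k)\in K$. We set $c_{jk}=0$ for $(j,k)\notin K$ and abbreviate
\[
v=c_{30},\qquad u=c_{31}.
\]
The algebra of formal power series at $0\in M$ is denoted by $\C\formal{M}$ and its maximal ideal by $\fm$.

We need two kinds of homogeneity. First, we assign the \emph{weights}
\[
w(x)=1,\qquad w(a)=-2,\qquad w(b)=-3,\qquad w(c_{jk})=j-k,
\]
and $w(\hat y)=-w(y)$ for each position $y$. Second, let $\sigma_1$ change the sign of all $c_{jk},\hat c_{jk}$, and let $\sigma_2$ change the sign of $a,b,\hat a,\hat b$, each fixing the remaining coordinates. These are commuting linear symplectic involutions. A function has \emph{parity} $(\epsilon_1,\epsilon_2)$ if $\sigma_i$ multiplies it by the sign $\epsilon_i$.

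Our Hamiltonians are
\begin{align}
h_1&=\sum_{(j,k)\in K}c_{jk}\,x^k\xi^j,\\
h_2&=\frac{ax^2}{2}+\frac{bx^3}{3}+\sum_{(j,k)\in K}\hat c_{jk}\,e_{jk},
\qquad e_{jk}=(j+1)\bigl(a\,c_{j+1,k-1}+b\,c_{j+1,k-2}\bigr),\\
h_3&=\sum_yw(y)\,y\hat y,
\end{align}
where the last sum runs over all positions. We write $V_\nu=V_{h_\nu}$. The vector field $V_3$ multiplies every monomial by its weight. One reads off that all three Hamiltonians have weight $0$, that their parities are $(-,+)$, $(+,-)$ and $(+,+)$, respectively, and that
\begin{equation}
\label{eq:Orders}
h_1\in\fm^4,\qquad h_2\in\fm^3,\qquad h_3\in\fm^2.
\end{equation}
We also record
\begin{equation}
\label{eq:e2k}
e_{21}=3av,\qquad e_{22}=3(au+bv),\qquad e_{23}=3bu.
\end{equation}

\begin{lemma}
\label{lem:Commutators}\
\begin{enumerate}
\item The functions $h_1,h_2,h_3$ Poisson commute.
\item For the Weyl--Moyal product, $h_3$ commutes with $h_1$ and $h_2$, and
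\begin{equation}
[h_1,h_2]_\star=\hbar^3A\qquad\text{with}\qquad A=\tfrac12\,b(v+ux).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Since $h_3$ is quadratic we have $\ad(h_3)=\hbar V_3$, and $V_3$ kills $h_1$ and $h_2$. If $j\geq0$ and $(j+1,k)\in K$, then $(j,k+1)$ and $(j,k+2)$ belong to $K$. Hence
\[
(ax+bx^2)\,\partial_\xi h_1=\sum_{(j,k)\in K}e_{jk}\,x^k\xi^j,
\]
which is the equation $\{h_1,h_2\}=0$.

The only momentum in $h_1$ is $\xi$, and the only momenta in $h_2$ are the $\hat c_{jk}$. Thus only $\partial_\xi\otimes\partial_x$ and $\partial_{c_{jk}}\otimes\partial_{\hat c_{jk}}$ contribute to $P^r(h_1,h_2)$. Now $\partial_{\hat c_{jk}}h_2=e_{jk}$ depends neither on $x$ nor on any momentum. For $r\geq2$ we therefore get $P^r(h_1,h_2)=\partial_\xi^rh_1\cdot\partial_x^rh_2$. This equals $12\,b(v+ux)$ for $r=3$ and vanishes for $r>3$. The claim follows from \eqref{eq:Commutator}.
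\end{proof}

\begin{remark}
The pairs $(x\xi^3,x^2/2)$ and $(\xi^3,x^3/3)$ have the same Poisson bracket, but their Weyl--Moyal commutators differ by a constant. This is the phenomenon found by Groenewold and van Hove \cite{Gro,vH}. In $\{h_1,h_2\}$ these two brackets occur with coefficients $au$ and $bv$. The variables $c_{jk}$ with $j\leq2$ serve to make the total bracket vanish.
\end{remark}

\subsection{The Degree Count}

To detect $A$ we use the linear functional
\begin{equation}
\Lambda\colon\C\formal{M}\to\C,\qquad
\Lambda(f)=\frac{\partial^2f}{\partial b\,\partial v}(0)-\frac{\partial^2f}{\partial a\,\partial u}(0).
\end{equation}
It only depends on the quadratic part of $f$.

\begin{lemma}
\label{lem:Lambda}
We have $\Lambda(A)=\frac12$ and $\Lambda\circ V_\nu=0$ for $\nu=1,2,3$.
\end{lemma}

\begin{proof}
The first claim is clear. By \eqref{eq:Orders} the image of $V_1$ lies in $\fm^3$. The quadratic part of $V_2f$ is a linear combination of first derivatives of the cubic part of $h_2$. By \eqref{eq:e2k}, the only terms of this cubic part which are divisible by $au$ or $bv$ are $3\hat c_{22}(au+bv)$, and $\Lambda(au+bv)=0$. Finally, $au$ and $bv$ have weight $0$, so they do not occur in $V_3f$.
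\end{proof}

The next statement will exclude every cancellation of the obstruction.

\begin{proposition}[Degree count]
\label{prop:DegreeCount}
Let $f_1,f_2\in\fm$ have weight $0$ and parities $(-,+)$ and $(+,-)$, respectively. If $V_1f_2-V_2f_1\in\fm^3$, then $\Lambda\{f_1,f_2\}=0$.
\end{proposition}

\begin{proof}
The coordinates of parity $(+,-)$ are $a,b,\hat a,\hat b$, and their weights are $\pm2$ and $\pm3$. No coordinate has parity $(-,-)$. A quadratic monomial of parity $(+,-)$ is therefore one of these four coordinates multiplied by $x$ or $\xi$, and its weight is again non-zero. Thus $f_2\in\fm^3$.

The only pair in $K$ with $j=k$ is $(2,2)$. Hence the linear part of $f_1$ is $\lambda c_{22}+\mu\hat c_{22}$ for some $\lambda,\mu\in\C$, and the quadratic part of $V_2f_1$ is
\[
3\lambda(au+bv)-2\mu(a\hat c_{13}+b\hat c_{14}).
\]
It vanishes by assumption, since $V_1f_2\in\fm^3$. We conclude that $\lambda=\mu=0$, so $f_1\in\fm^2$. Then $\{f_1,f_2\}\in\fm^3$, where $\Lambda$ is zero.
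\end{proof}

\section{Suspension over a Torus}
\label{sec:Suspension}

\subsection{The Manifolds}

We use a version of the usual suspension of commuting flows which does not require them to be complete. Fix $n\geq3$ and consider the abelian variety
\[
B=(\C/\Z[\I])^{2n},
\]
with coordinates $z_1,\dots,z_{2n}$ and the constant symplectic structure in which $z_{n+\nu}$ is the momentum of $z_\nu$. We put $V_\nu=0$ for $\nu>3$. For $s\in\C$ we define the operators
\begin{equation}
L_\nu=\frac{\partial}{\partial\bar z_\nu}+sV_\nu,\qquad\nu=1,\dots,2n,
\end{equation}
on $B\times M$. They commute by Lemma~\ref{lem:Commutators}. Let $\cO_s$ be the sheaf of smooth functions on $B\times M$ which are holomorphic along $M$ and annihilated by all $L_\nu$.

We extend the involutions $\sigma_1,\sigma_2$ to $B\times M$ by letting them act on $B$ as
\begin{align*}
\sigma_1&\colon(z_1,z_{n+1},z_{n+3})\mapsto(-z_1,-z_{n+1},z_{n+3}+\tfrac12),\\
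\sigma_2&\colon(z_2,z_{n+2},z_{n+3})\mapsto(-z_2,-z_{n+2},z_{n+3}+\tfrac{\I}{2}),
\end{align*}
with the other coordinates fixed. They generate a group $\Delta\cong(\Z/2)^2$.

\begin{proposition}[Suspension]
\label{prop:Suspension}\
\begin{enumerate}
\item The pair $\tilde X_s=(B\times M,\cO_s)$ is a complex manifold of dimension $2n+34$, and $\{\cdot,\cdot\}_B+\{\cdot,\cdot\}_M$ is the bracket of a holomorphic symplectic form on it. Both depend holomorphically on $s$.
\item The subset $B=B\times\{0\}$ is a complex submanifold, carrying its original complex structure.
\item The group $\Delta$ acts freely on $\tilde X_s$ by holomorphic symplectomorphisms.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\varphi_t$, for $t\in\C^3$, be the joint local flow of $V_1,V_2,V_3$. Given a point $(z^0,m^0)$, put $\tau_\nu=\bar z_\nu-\bar z^0_\nu$ near $z^0$, for $\nu=1,2,3$. Then
\begin{equation}
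\label{eq:Chart}
\Phi(z,m)=\bigl(z,\varphi_{-s\tau(z)}(m)\bigr)
\end{equation}
is a diffeomorphism near $(z^0,m^0)$, and it is holomorphic and symplectic on each fibre over $B$. For $F$ holomorphic along $M$ the chain rule gives
\[
L_\nu(F\circ\Phi)=\frac{\partial F}{\partial\bar z_\nu}\circ\Phi
\qquad\text{and}\qquad
\frac{\partial}{\partial z_\nu}(F\circ\Phi)=\frac{\partial F}{\partial z_\nu}\circ\Phi.
\]
Hence $\Phi$ identifies $\cO_s$ and its bracket with the holomorphic functions on the product $B\times M$ and their bracket. It is thus a holomorphic Darboux chart, and it depends holomorphically on $s$. The second part holds because all $V_\nu$ vanish at $0\in M$.

The action of $\Delta$ is free already on the coordinate $z_{n+3}$. By the parities of the Hamiltonians, $\sigma_1$ and $\sigma_2$ map each $L_\nu$ to $\pm L_\nu$. They also preserve both brackets, which proves the last part.
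\end{proof}

We now define
\begin{equation}
X_s=\tilde X_s/\Delta\qquad\text{and}\qquad Y=B/\Delta\subseteq X_s.
\end{equation}

\subsection{Jets along the Torus}

Let $\hO$ be the sheaf on $B$ of formal power series in the coordinates of $M$, with smooth coefficients, which are annihilated by all $L_\nu$. Taylor expansion along $M$ is a $\Delta$-equivariant Poisson morphism $\cO_s|_B\to\hO$. In a chart \eqref{eq:Chart} centred at a point of $B$, the sections of $\hO$ are the series
\begin{equation}
\label{eq:LocalForm}
F=\exp\Bigl(-s\sum_{\nu=1}^3\tau_\nu V_\nu\Bigr)F'
\qquad\text{with}\qquad F'\in\cO_B\formal{M}.
\end{equation}
The exponential makes sense because $V_3$ is diagonal, while $V_1$ and $V_2$ raise the order of vanishing. By Lemma~\ref{lem:Lambda} we have $\Lambda(F)=\Lambda(F')$, so $\Lambda$ defines a morphism of sheaves $\hO/\C\to\cO_B$. The pairing $(F,G)\mapsto\Lambda\{F,G\}$ then induces a cup product
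\begin{equation}
\langle\cdot,\cdot\rangle\colon
\Cohom^1(B,\hO/\C)\times\Cohom^1(B,\hO/\C)\to\Cohom^2(B,\cO_B).
\end{equation}
Recall that the forms $\D\bar z_\mu\wedge\D\bar z_\nu$ with $\mu<\nu$ give a basis of $\Cohom^2(B,\cO_B)$.

Only finitely many Taylor coefficients enter this pairing. Put $J=\fm/\fm^4$ and let $J_w$ be its component of weight $w$. The $J$-valued functions on $B$ annihilated by all $L_\nu$ are the sections of a holomorphic vector bundle $\cJ$. Its Dolbeault complex is $\Omega^{0,\bullet}(B)\otimes J$, with differential $\sum_\nu\D\bar z_\nu\wedge L_\nu$. Truncation gives morphisms
\[
\hO\to\cO_B\oplus\cJ\qquad\text{and}\qquad\jmath\colon\hO/\C\to\cJ.
\]

\begin{lemma}[Homogeneous representatives]
\label{lem:Representatives}
Let $0<|s|<\frac17$. Then the constant forms with values in $J_0$ form a $\Delta$-invariant subcomplex of $\Omega^{0,\bullet}(B)\otimes J$ which computes $\Cohom^\bullet(B,\cJ)$.
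\end{lemma}

\begin{proof}
We decompose the complex by Fourier modes and by weights. The modes are indexed by $\gamma\in\Z[\I]^{2n}$, where $\partial/\partial\bar z_\nu$ acts by $\pi\I\gamma_\nu$. On the summand belonging to $(\gamma,w)$ we obtain the Koszul complex of the commuting operators $L_\nu$ on $J_w$. Here $L_3$ is the scalar $\pi\I\gamma_3+sw$. For $\nu\neq3$, the operator $L_\nu$ is the sum of $\pi\I\gamma_\nu$ and a nilpotent operator independent of $\gamma$.

The weights of the coordinates are at most $7$ in absolute value. Hence $|w|\leq21$ and $|sw|<\pi$. For $(\gamma,w)\neq(0,0)$, one of the $L_\nu$ is therefore invertible, and the norm of its inverse is bounded independently of $\gamma$. This inverse, composed with the contraction by $\partial/\partial\bar z_\nu$, is a contracting homotopy of the summand. By the uniform bound these homotopies preserve rapid decay of Fourier coefficients, so together they act on smooth forms. Only the summand $(0,0)$ remains, and $\Delta$ preserves it.
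\end{proof}

\begin{proposition}
\label{prop:Vanishing}
Let $0<|s|<\frac17$ and let $\kappa\in\Cohom^1(B,\hO/\C)$ be $\Delta$-invariant. Then the coefficient of $\D\bar z_1\wedge\D\bar z_2$ in $\langle\kappa,\kappa\rangle$ is zero.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:Representatives} and averaging over $\Delta$, the class $\jmath(\kappa)$ is represented by a closed $\Delta$-invariant form
\[
\eta=\sum_{\nu=1}^{2n}\D\bar z_\nu\otimes f_\nu
\qquad\text{with constant }f_\nu\in J_0.
\]
We treat the two summands of the pairing $\Lambda\{F,G\}_B+\Lambda\{F,G\}_M$ separately.

The first is a linear combination of the pairings $\Lambda(\partial_{z_\mu}F\cdot\partial_{z_\nu}G)$. Each $\partial_{z_\mu}$ commutes with all $L_\nu$ and so defines a morphism $\hO/\C\to\cO_B\oplus\cJ$. The $\cJ$-component of $\partial_{z_\mu}\kappa$ is represented by $\partial_{z_\mu}\eta=0$. Thus all classes $\partial_{z_\mu}\kappa$ lie in $\Cohom^1(B,\cO_B)$. The pairing $(F,G)\mapsto\Lambda(FG)$ on $\cO_B\oplus\cJ$ vanishes when both arguments lie in $\cO_B$. Hence the first summand does not contribute to $\langle\kappa,\kappa\rangle$.

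Since $\{\fm^4,\C\formal{M}\}\subseteq\fm^3$, the second summand factors through $\jmath$ and a bilinear bundle map $\cJ\times\cJ\to\cO_B$, which is holomorphic by Lemma~\ref{lem:Lambda}. Its cup product is computed by wedging Dolbeault representatives. Up to sign, the coefficient we are looking for is therefore $2\Lambda\{f_1,f_2\}$.

Invariance of $\eta$ implies that $f_1$ has parity $(-,+)$ and that $f_2$ has parity $(+,-)$. Closedness of $\eta$ gives $s(V_1f_2-V_2f_1)=0$ in $J$. Viewing $f_1$ and $f_2$ as polynomials of degree at most $3$, we obtain $\Lambda\{f_1,f_2\}=0$ from Proposition~\ref{prop:DegreeCount}.
\end{proof}

\section{Non-Existence of Quantizations}
\label{sec:NonExistence}

\subsection{The Obstruction}

We now derive an equation which every first order class has to satisfy. It is an explicit instance of the obstruction studied in \cite{NT,BGNT}, but we do not rely on the general description given there.

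\begin{proposition}[Obstruction]
\label{prop:Obstruction}
Let $\cA$ be a quantization of an open neighbourhood of $B$ in $\tilde X_s$, and let $\kappa\in\Cohom^1(B,\hO/\C)$ be the image of $\kappa(\cA)$ under Taylor expansion. Then
\begin{equation}
\label{eq:Obstruction}
\langle\kappa,\kappa\rangle=\pm s^2\,[\D\bar z_1\wedge\D\bar z_2],
\end{equation}
where the sign only depends on the convention for the Dolbeault isomorphism.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:NormalForm} we can cover $B$ by balls $U_\alpha$ such that, near $U_\alpha$, the sheaf $\cA$ is trivialized by the Weyl--Moyal product of a chart \eqref{eq:Chart}. Let $\tau^\alpha_\nu$ be the functions defining this chart and put
\[
t^\nu_{\alpha\beta}=s(\tau^\alpha_\nu-\tau^\beta_\nu),\qquad\nu=1,2,3.
\]
These are locally constant cocycles, and $[t^\nu]\in\Cohom^1(B,\cO_B)$ corresponds to $\pm s\,\D\bar z_\nu$. By \eqref{eq:LocalForm}, a section of $\hO$ is carried from the chart $\beta$ to the chart $\alpha$ by
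\[
g_{\alpha\beta}=\exp\Bigl(\sum_{\nu=1}^3t^\nu_{\alpha\beta}V_\nu\Bigr).
\]
Written in the charts, a gluing map of $\cA$ is a change of charts followed by a series of differential operators. It therefore acts on Taylor series. In this way we obtain automorphisms $T_{\alpha\beta}$ of the Weyl--Moyal sheaf $\cO_B\formal{M}\formal{\hbar}$ over $U_\alpha\cap U_\beta$ with
\begin{equation}
\label{eq:Cocycle}
T_{\alpha\beta}T_{\beta\gamma}=T_{\alpha\gamma}
\qquad\text{and}\qquad
T_{\alpha\beta}\equiv g_{\alpha\beta}\mod\hbar.
\end{equation}

We compare them with explicit lifts of the $g_{\alpha\beta}$. Consider the derivations $D_\nu=\hbar^{-1}\ad(h_\nu)=V_\nu+O(\hbar^2)$. The derivation $D_3=V_3$ is diagonal and commutes with $D_1$ and $D_2$. If we give degree $1$ to the coordinates of $M$ and degree $2$ to $\hbar$, then $D_1$ and $D_2$ raise the degree, by \eqref{eq:Orders}. Hence
\[
G_{\alpha\beta}=\exp\Bigl(\sum_{\nu=1}^3t^\nu_{\alpha\beta}D_\nu\Bigr)=g_{\alpha\beta}+O(\hbar^2)
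\]
is a well-defined automorphism, and Lie series in $D_1$ and $D_2$ converge. The Baker--Campbell--Hausdorff formula gives
\[
\log\bigl(G_{\alpha\beta}G_{\beta\gamma}G_{\alpha\gamma}^{-1}\bigr)
=\theta_{\alpha\beta\gamma}[D_1,D_2]+\cdots,
\qquad
\theta_{\alpha\beta\gamma}=\tfrac12\bigl(t^1_{\alpha\beta}t^2_{\beta\gamma}-t^2_{\alpha\beta}t^1_{\beta\gamma}\bigr).
\]
The omitted terms are multiples of $[D_{\nu_1},[\dots,[D_{\nu_l},[D_1,D_2]]\dots]]$ with $l\geq1$. By Lemma~\ref{lem:Commutators} we have $[D_1,D_2]=\hbar^2V_A+O(\hbar^4)$. Thus, modulo $\hbar^4$, such a term is $\hbar^2$ times the Hamiltonian vector field of $V_{\nu_1}\cdots V_{\nu_l}A$. Together with Lemma~\ref{lem:Lambda} this shows that
\begin{equation}
\label{eq:Defect}
G_{\alpha\beta}G_{\beta\gamma}
=\bigl(\id+\hbar^2V_{A_{\alpha\beta\gamma}}+O(\hbar^3)\bigr)G_{\alpha\gamma}
\qquad\text{with}\qquad
\Lambda(A_{\alpha\beta\gamma})=\tfrac12\theta_{\alpha\beta\gamma}.
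\end{equation}

Lemma~\ref{lem:Automorphisms}, applied to $T_{\alpha\beta}G_{\alpha\beta}^{-1}$, allows us to write
\[
T_{\alpha\beta}
=\exp\bigl(\hbar V_{f_{\alpha\beta}}+\hbar^2V_{k_{\alpha\beta}}+O(\hbar^3)\bigr)G_{\alpha\beta}.
\]
We regard $f_{\alpha\beta}$, $k_{\alpha\beta}$ and $A_{\alpha\beta\gamma}$ as sections of $\hO/\C$ by means of the chart $\alpha$. Since $G_{\alpha\beta}$ has no term of order $\hbar$, the cocycle $(f_{\alpha\beta})$ represents $\kappa$.

Now we insert this into \eqref{eq:Cocycle}. Modulo $\hbar^3$, conjugation by $G_{\alpha\beta}$ merely rewrites $\hbar V_{f_{\beta\gamma}}+\hbar^2V_{k_{\beta\gamma}}$ in the chart $\alpha$. Using \eqref{eq:Defect} and comparing logarithms in order $\hbar^2$, we find
\[
k_{\alpha\beta}+k_{\beta\gamma}-k_{\alpha\gamma}
+\tfrac12\{f_{\alpha\beta},f_{\beta\gamma}\}+A_{\alpha\beta\gamma}=0
\qquad\text{in }\hO/\C.
\]
After applying $\Lambda$, the first three terms form a coboundary with values in $\cO_B$. The cocycle $\theta$ represents $[t^1]\cup[t^2]$, so we arrive at $\langle\kappa,\kappa\rangle=-[t^1]\cup[t^2]$. This is \eqref{eq:Obstruction}.
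\end{proof}

\subsection{The Main Theorem}

\begin{theorem}[Non-existence]
\label{thm:Main}
Let $n\geq3$ and consider the holomorphic family of symplectic manifolds $X_s$ of complex dimension $2n+34$.
\begin{enumerate}
\item The manifold $X_0$ is quasi-projective and admits a quantization.
\item For $0<|s|<\frac17$ the manifold $X_s$ admits no quantization. More precisely, no open neighbourhood of the compact submanifold $Y$ in $X_s$ admits one.
\end{enumerate}
\end{theorem}

\begin{proof}
The manifold $X_0$ is the quotient of the quasi-projective variety $B\times M$ by a finite group acting freely and algebraically. The Weyl--Moyal product is invariant under affine symplectic maps. It is thus globally defined on $B\times M$ and descends to $X_0$.

For the second part, suppose that a neighbourhood of $Y$ has a quantization, and let $\cA$ be its pull-back to $\tilde X_s$. The class $\kappa(\cA)$ is a pull-back as well, so it is $\Delta$-invariant, and the same holds for its image $\kappa\in\Cohom^1(B,\hO/\C)$. By Proposition~\ref{prop:Vanishing} the coefficient of $\D\bar z_1\wedge\D\bar z_2$ in $\langle\kappa,\kappa\rangle$ is zero. By Proposition~\ref{prop:Obstruction} it equals $\pm s^2\neq0$, a contradiction.
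\end{proof}

\begin{remark}\
\begin{enumerate}
\item All $X_s$ have the same underlying smooth manifold. The existence of a quantization is therefore neither a topological property nor stable under small deformations.
\item Each $X_s$ is quantized by a DQ-algebroid \cite{PS,KS}. The endomorphisms of a global object of such an algebroid would form a quantization in our sense. For $0<|s|<\frac17$, no DQ-algebroid quantizing $X_s$ can therefore have a global object. Hence the use of stacks in \cite{Kon01,PS,CH} cannot be avoided for complex manifolds, and the cohomological hypothesis in \cite{NT} cannot simply be dropped.
\item We have not tried to minimize the dimension. The manifolds $X_s$ are not compact, and we do not claim that they are algebraic for $s\neq0$. The theorem thus leaves open the existence problem for compact non-K\"ahler manifolds and for smooth algebraic varieties.
\end{enumerate}
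\end{remark}

\begin{thebibliography}{BGNT07}

\bibitem[BK04]{BK}
R. Bezrukavnikov and D. Kaledin, \emph{Fedosov quantization in algebraic context}, Mosc. Math. J. 4 (2004), 559--592.

\bibitem[BGNT07]{BGNT}
P. Bressler, A. Gorokhovsky, R. Nest and B. Tsygan, \emph{Deformation quantization of gerbes}, Adv. Math. 214 (2007), 230--266.

\bibitem[CH11]{CH}
D. Calaque and G. Halbout, \emph{Weak quantization of Poisson structures}, J. Geom. Phys. 61 (2011), 1401--1414.

\bibitem[DL83]{DL}
M. De Wilde and P. B. A. Lecomte, \emph{Existence of star-products and of formal deformations of the Poisson Lie algebra of arbitrary symplectic manifolds}, Lett. Math. Phys. 7 (1983), 487--496.

\bibitem[DES25]{DES}
M. Dippell, C. Esposito and J. Schnitzer, \emph{Classification and reduction of homogeneous star products}, arXiv preprint, July 2025.

\bibitem[Fed94]{Fed}
B. V. Fedosov, \emph{A simple geometrical construction of deformation quantization}, J. Differential Geom. 40 (1994), 213--238.

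\bibitem[Gro46]{Gro}
H. J. Groenewold, \emph{On the principles of elementary quantum mechanics}, Physica 12 (1946), 405--460.

\bibitem[Kas96]{Kas}
M. Kashiwara, \emph{Quantization of contact manifolds}, Publ. Res. Inst. Math. Sci. 32 (1996), 1--7.

\bibitem[KS12]{KS}
M. Kashiwara and P. Schapira, \emph{Deformation quantization modules}, Ast\'erisque 345 (2012).

\bibitem[Kon01]{Kon01}
M. Kontsevich, \emph{Deformation quantization of algebraic varieties}, Lett. Math. Phys. 56 (2001), 271--294.

\bibitem[Kon03]{Kon03}
M. Kontsevich, \emph{Deformation quantization of Poisson manifolds}, Lett. Math. Phys. 66 (2003), 157--216.

\bibitem[Mat97]{Mat}
O. Mathieu, \emph{Homologies associated with Poisson structures}, in: Deformation Theory and Symplectic Geometry, Math. Phys. Stud. 20, Kluwer, 1997, 177--199.

\bibitem[NT01]{NT}
R. Nest and B. Tsygan, \emph{Deformations of symplectic Lie algebroids, deformations of holomorphic symplectic structures, and index theorems}, Asian J. Math. 5 (2001), 599--635.

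\bibitem[PS04]{PS}
P. Polesello and P. Schapira, \emph{Stacks of quantization-deformation modules on complex symplectic manifolds}, Int. Math. Res. Not. 2004, no. 49, 2637--2664.

\bibitem[VdB07]{VdB}
M. Van den Bergh, \emph{On global deformation quantization in the algebraic case}, J. Algebra 315 (2007), 326--395.

\bibitem[vH51]{vH}
L. van Hove, \emph{Sur certaines repr\'esentations unitaires d'un groupe infini de transformations}, Acad. Roy. Belg. Cl. Sci. M\'em. 26 (1951), no. 6.

\bibitem[Yek05]{Yek}
A. Yekutieli, \emph{Deformation quantization in algebraic geometry}, Adv. Math. 198 (2005), 383--432.

\end{thebibliography}

\end{document}
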